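\documentclass[a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tors}{Tors}

\title{Equivariant Topological Brauer Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

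\begin{document}

\begin{abstract}
By a theorem of Serre, the torsion twists on a finite complex are exactly those that come from bundles of matrix algebras.
Tu, Xu, and Laurent-Gengoux conjectured that the same holds for every proper Lie groupoid with compact orbit space.
We prove their conjecture for all actions of compact Lie groups, and show that the period and the index of an equivariant twist have the same prime divisors.
We deduce that a proper Lie groupoid with compact orbit space comes from an action of a compact Lie group if and only if it has a representation on which the isotropy groups act with finite kernels.
For groupoids without such a representation the conjecture is false, and we give counterexamples of every order.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A twist on a space $X$ is a principal $PU(\Hi)$-bundle $P \to X$, and it is classified by an element $[P] \in H^3(X;\Z)$.
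The cycles of $P$-twisted K-theory are in general infinite-dimensional.
One would prefer to use twisted vector bundles of finite rank, or equivalently to replace $P$ by a bundle of matrix algebras.
Taking determinants shows that this is only possible if $[P]$ is torsion.
Serre proved that on a finite complex there is no other obstruction \cite[Th\'eor\`eme 1.6]{Grothendieck}.

The same question can be asked when a compact Lie group $G$ acts on $X$, so that twists are classified by $H^3_G(X;\Z)$, and more generally for a proper Lie groupoid.
Tu, Xu, and Laurent-Gengoux conjectured that every torsion twist on a proper Lie groupoid with compact orbit space has a non-zero twisted vector bundle \cite[Conjecture 5.7]{TXL}; see also \cite{FarsiGillaspy}.
When all isotropy groups are finite, this follows from a theorem of Pardon \cite{Pardon}.
For isotropy groups of positive dimension it has, to our knowledge, remained open, even for actions of tori.
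Our main theorem settles the case of compact Lie groups:

\begin{theorem*}[Theorem \ref{thm:main} and Corollary \ref{cor:brauer}]
Let $G$ be a compact Lie group and $X$ a finite $G$-CW-complex.
Every torsion twist on $X$ has a $G$-equivariant twisted vector bundle of finite positive rank.
The equivariant Brauer group is therefore
\[
    \Br_G(X) \cong \Tors H^3_G(X;\Z).
\]
\end{theorem*}

It follows that twisted equivariant K-theory with a torsion twist is a Grothendieck group of finite-dimensional bundles.
We also show in Corollary \ref{cor:index} that the greatest common divisor of the possible ranks divides a power of the order of the twist.

Call a representation of a Lie groupoid \emph{almost faithful} if every isotropy group acts with finite kernel.
The main theorem leads to a criterion for a groupoid to come from a group action, and to an answer to the conjecture.

\begin{theorem*}[Theorems \ref{thm:groupoid} and \ref{thm:counter}]
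A proper Lie groupoid with compact orbit space is Morita equivalent to the action of a compact Lie group on a compact manifold if and only if it has an almost faithful representation.
The conjecture of Tu, Xu, and Laurent-Gengoux holds for these groupoids.
It is false in general: for each $n \geq 2$ there is a proper Lie groupoid with orbit space $S^1$ and a twist of order $n$ that has no non-zero twisted vector bundle.
\end{theorem*}

If the isotropy groups are finite, then the zero representation is almost faithful, and we recover Pardon's theorem that compact orbifolds are global quotients.

Our strategy resembles the proof by Dove and Schick that equivariant T-duality is an isomorphism for all compact Lie groups \cite{DoveSchick}.
They check their statement on orbits and assemble it cell by cell.
They pull back to a space on which the duality becomes trivial.
To see that nothing is lost, they restrict to subgroups small enough for a computation with characters.
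We make three analogous moves.
The map that we show to be an isomorphism on orbits is the $n$th tensor power, where $n$ is the order of the twist.
The small subgroup is a maximal torus $T$, and the trivialising pull-back is along the $n$th power map of $T$.
One new difficulty is that we need actual bundles and not K-theory classes.
For this reason we localise at a representation in place of passing to rational coefficients, and we return from $T$ to $G$ by an averaging procedure that approximately preserves projections.

We do not attempt to optimise the rank of our bundles.
We also leave open which individual torsion twists are finite-dimensional on a groupoid with no almost faithful representation.

\section{Background on Torsion Twists}

Twisted K-theory was first defined by Donovan and Karoubi using bundles of matrix algebras \cite{DonovanKaroubi}, and Serre's theorem says that their definition covers all torsion twists.
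Serre's proof is by obstruction theory.
Tensoring with larger and larger trivial bundles makes the homotopy groups of the unitary groups rational, and a torsion class cannot produce a rational obstruction.
Antieau and Williams showed that the period and index of a torsion twist have the same prime divisors \cite{AntieauWilliams}.

For a finite group $G$, the equivariant statement follows at once: one takes a non-equivariant twisted bundle and forms the sum of its translates.
L\"uck and Oliver constructed vector bundles for proper actions of discrete groups by killing obstructions with direct sums and tensor powers \cite{LuckOliver}.
Pardon proved that every compact orbispace has a vector bundle whose fibres are multiples of the regular representations of the isotropy groups \cite{Pardon}.
Applied to a gerbe with finite cyclic band, this gives the conjecture for orbifolds.
The connection between Brauer groups and presentations as global quotients goes back to Edidin, Hassett, Kresch, and Vistoli in algebraic geometry \cite{EHKV}, and was studied for orbifolds by Henriques and Metzler \cite{HenriquesMetzler}.
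Section \ref{sec:groupoids} follows their reduction to gerbes.

Regular representations matter because they are compatible with restriction to subgroups and contain every irreducible representation.
A group of positive dimension has no finite-dimensional substitute.
This is a real obstacle: Phillips \cite{Phillips} and L\"uck and Oliver \cite{LuckOliver} used groups of the form $T^2 \rtimes \Z$ to show that a proper action can have too few vector bundles.
Our counterexample is a central extension of a group of this form.

Two further ingredients are borrowed from operator algebras.
The localised groups in Section \ref{sec:orbit} are those that occur for the product type actions studied by Handelman and Rossmann \cite{HandelmanRossmann}.
The averaging in Section \ref{sec:general} is Berezin--Toeplitz quantisation of a flag manifold \cite{Berezin,BMS}.
We prove what we need about both.

\section{Twisted Bundles: The Setup}\label{sec:setup}

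Let $G$ be a compact Lie group and $X$ a compact $G$-space.
Let $\Hi$ be a separable infinite-dimensional Hilbert space, and give $U(\Hi)$ the strong topology.
A \emph{twist} is a $G$-equivariant principal $PU(\Hi)$-bundle $P \to X$ with the following local form.
Each $x \in X$ has a $G_x$-invariant neighbourhood $U$ with $P|_U \cong U \times PU(\Hi)$, where $G_x$ acts on the second factor through a homomorphism $G_x \to PU(\Hi)$.
This homomorphism determines a central extension
\[
    1 \to U(1) \to \hat G_x \to G_x \to 1.
\]
The twist is \emph{stable} if, for every $x$, each irreducible representation of $\hat G_x$ on which $U(1)$ acts by scalar multiplication occurs infinitely often in $\Hi$.
On a finite $G$-CW-complex, stable twists are classified by $H^3_G(X;\Z)$ \cite[Proposition 6.3]{AtiyahSegal}.

\begin{definition}
A \emph{bundle of weight $k$} is a Hermitian vector bundle of finite rank over $P$, with commuting unitary actions of $G$ and $U(\Hi)$ that cover the actions on $P$, such that a scalar $z \in U(1)$ acts as $z^k$.
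A \emph{twisted bundle} is a bundle of weight $1$.
\end{definition}

We think of these as bundles over $X$ whose fibre at $x$ is a representation of $\hat G_x$.
We use the following standard facts; see \cite[\S 6]{AtiyahSegal}, \cite[\S\S 2--3]{FHT} and \cite[\S\S 2, 5]{TXL}.
\begin{enumerate}
\item Twists and bundles can be pulled back along $G$-maps and group homomorphisms, and induced along inclusions of groups.
Weights add under tensor products, and bundles of weight $0$ are $G$-vector bundles on $X$.
\item For a stable twist on a finite $G$-CW-complex, there is a line bundle of weight $k$ if and only if $k[P]=0$.
In particular, a twisted bundle of rank $r$ forces $r[P]=0$.
\item Twists and bundles are homotopy invariant, and bundles can be glued along the attaching map of a cell.
A twist on $G/H \times D^d$ is pulled back from $G/H$.
Bundles on this cell are then the same as $\hat H$-vector bundles on $D^d$, with $\hat H$ acting trivially on the base, and likewise on its boundary.
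\item A $U(1)$-central extension of a groupoid Morita equivalent to $G \ltimes X$ determines a stable twist.
The bundles of weight $k$ correspond to the representations of the extension on which $z \in U(1)$ acts as $z^k$.
\end{enumerate}

Let $\K$ denote the compact operators on $\Hi$, and let $A_P$ be the $G$-C*-algebra of sections of $P \times_{PU(\Hi)} \K$.
By definition, $K^*_G(X,P) = K_*^G(A_P)$.
The algebra $A_P$ acts on $\Hi_P = P \times \Hi$, which is a twisted bundle except that it has infinite rank.

\begin{lemma}\label{lem:projections}
Let $V$ be a finite-dimensional representation of $G$.
The range of a $G$-invariant projection in $A_P \otimes \End(V)$ is a twisted bundle.
Conversely, if $P$ is stable and $L \subseteq G$ is a closed subgroup, then every $L$-equivariant twisted bundle is the range of an $L$-invariant projection in some $M_m(A_P)$.
\end{lemma}

\begin{proof}
A norm continuous family of compact projections has locally constant finite rank, which proves the first statement.
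For the second, let $E$ be an $L$-equivariant twisted bundle.
By stability and Frobenius reciprocity, $E_x$ embeds $\hat L_x$-equivariantly in $\Hi$.
Extending and averaging, we get an $L$-equivariant map $E \to \Hi_P$ that is injective near the orbit of $x$.
Finitely many of these maps give an embedding $E \to \Hi_P^{\oplus m}$, and we take the projection onto its image.
\end{proof}

\section{Roots over an Orbit}\label{sec:orbit}

If $\Lambda$ is a line bundle of weight $n$ and $E$ is a twisted bundle, then $E^{\otimes n} \otimes \Lambda^{-1}$ is untwisted.
We shall construct $E$ together with an isomorphism between this bundle and a fixed representation.
This section shows that such an $n$th root can be extended across a cell, provided its fibres are correct.

Fix $n \geq 2$ and a compact Lie group $\hat H$.
For a unitary representation $U$, let $\Aut(U)$ be its group of unitary automorphisms, and let $R_U \subseteq R(\hat H)$ be the subgroup spanned by the irreducible representations occurring in $U$.
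Note that $[U'] \cdot R_U \subseteq R_{U \otimes U'}$ for every representation $U'$.

Suppose we are given non-zero representations $W = \C^n \otimes W_1$ and $e$, a one-dimensional representation $\Lambda$, and an integer $k \geq 1$ such that
\begin{equation}\label{eq:root}
    e^{\otimes n} \cong \Lambda \otimes W^{\otimes kn}.
\end{equation}
Write $e_j = e \otimes W^{\otimes j}$.
Tensoring with the identity of $W$ and of $W^{\otimes n}$ makes $\Aut(e_j)$ and $\Aut(e_j^{\otimes n})$ into direct systems, and
\[
    \theta \colon \Aut(e_j) \to \Aut(e_j^{\otimes n}), \quad g \mapsto g^{\otimes n},
\]
is a map of direct systems.

\begin{lemma}\label{lem:power}
For every $i \geq 0$, the map $\theta$ induces an isomorphism
\[
    \varinjlim_j \pi_i \Aut(e_j) \xrightarrow{\,\,\cong\,\,} \varinjlim_j \pi_i \Aut(e_j^{\otimes n}).
\]
\end{lemma}

\begin{proof}
The group $\Aut(U)$ is a product of unitary groups, one for each irreducible representation occurring in $U$.
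Suppose all the non-zero multiplicities are large compared with $i$.
By Bott periodicity, $\pi_i \Aut(U)$ vanishes for even $i$.
For odd $i$, the clutching construction identifies it with
\[
    R_U \subseteq R(\hat H) \cong \tilde K_{\hat H}(S^{i+1}),
\]
and $g \mapsto g \otimes 1_{U'}$ induces multiplication by $[U']$.
All multiplicities in $e_j$ and $e_j^{\otimes n}$ are divisible by $n^j$, so this description applies for large $j$.
We may therefore assume that $i$ is odd.

Let $w = [W]$, and for a representation $U$ put
\[
    M(U) = \bigcup_{j \geq 0} w^{-j} R_{U \otimes W^{\otimes j}} \subseteq R(\hat H)[w^{-1}].
\]
The union is increasing, and the two direct limits are $M(e)$ and $M(e^{\otimes n})$.
The automorphism $g^{\otimes n}$ is a product of $n$ factors, each conjugate to $g \otimes 1$ in the connected group $\Aut(e_j^{\otimes n})$.
Thus $\theta$ acts at stage $j$ as multiplication by $n[e_j]^{n-1}$.
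On the limits it is multiplication by $n[e]^{n-1}$.

By \eqref{eq:root}, this element is invertible in $R(\hat H)[w^{-1}]$, with inverse
\[
    u = [e]\,[\Lambda]^{-1}\,[W_1]\, w^{-(kn+1)}.
\]
It remains to check that $u M(e^{\otimes n}) \subseteq M(e)$.
Let $y \in R_{e^{\otimes n} \otimes W^{\otimes j}}$.
Using \eqref{eq:root} again, $[e][\Lambda]^{-1}[W_1]\,y$ only involves irreducible representations occurring in $e_{kn+j} \otimes W_1$.
These are the ones occurring in $e_{kn+j+1}$.
Hence $u w^{-j} y \in w^{-(kn+j+1)} R_{e_{kn+j+1}} \subseteq M(e)$.
\end{proof}

\begin{proposition}\label{prop:extend}
Let $d \geq 1$ and let $E$ be an $\hat H$-vector bundle on $S^{d-1}$, with trivial action on the base, whose fibres are all isomorphic to $e$.
Let $\varphi$ be a unitary isomorphism from $E^{\otimes n}$ to the product bundle with fibre $\Lambda \otimes W^{\otimes kn}$.
Then, for some $j$, the pair $(E \otimes W^{\otimes j}, \varphi \otimes 1)$ extends over $D^d$.
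\end{proposition}

\begin{proof}
The case $d=1$ holds because $\Aut(e^{\otimes n})$ is connected, so let $d \geq 2$.
The bundle $E$ is classified by an element of $\pi_{d-2}\Aut(e)$.
Its image under $\theta$ classifies $E^{\otimes n}$ and is therefore zero.
By the injectivity in Lemma \ref{lem:power}, $E \otimes W^{\otimes j}$ is a product bundle for large $j$.

Choose a trivialisation.
Up to a fixed isomorphism of representations, $\varphi \otimes 1$ is now a map $\gamma \colon S^{d-1} \to \Aut(e_j^{\otimes n})$.
By the surjectivity in Lemma \ref{lem:power}, after increasing $j$ we have $\gamma \simeq \theta \circ g$ for some $g \colon S^{d-1} \to \Aut(e_j)$.
Changing the trivialisation by $g$ replaces $\gamma$ with $\gamma \cdot (\theta \circ g)^{-1}$.
This map is null-homotopic, so it extends over the disk.
\end{proof}

\section{Admissibility and Torus Actions}\label{sec:torus}

In this section $T$ is a torus, $X$ is a finite $T$-CW-complex, $P$ is a twist that need not be stable, and $\Lambda$ is a line bundle of weight $n \geq 2$.
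To apply Proposition \ref{prop:extend}, we need a solution of \eqref{eq:root} at every point, and the solutions must be compatible with restriction.
We shall see that they exist after a pull-back.

The fibre $\Lambda_x$ is a character of $\hat T_x$.
Its kernel $\tilde T_x$ is a central extension of $T_x$ by the group $\mu_n$ of $n$th roots of unity.
Since $\hat T_x = U(1) \cdot \tilde T_x$, representations of $\hat T_x$ of weight $1$ are the same as representations of $\tilde T_x$ on which $\mu_n$ acts by scalar multiplication.

For a closed subgroup $H \subseteq T$, put
\[
    H' = \bigcap_{j \geq 0} \{ h^{n^j} \mid h \in H \}.
\]
This is the union of those components of $H$ whose order in $\pi_0(H)$ is prime to $n$.
The order of $H/H'$ divides a power of $n$, and $\Hom(H',\mu_n)$ is trivial.
If $L \subseteq H$, then $L' \subseteq H'$.

\begin{definition}
The pair $(P,\Lambda)$ is \emph{admissible} if, for every $x \in X$, the extension $\tilde T_x \to T_x$ has a splitting $\sigma_x$ over $T_x'$.
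\end{definition}

Such a splitting is unique because $\Hom(T_x',\mu_n)$ is trivial.
Let $[n] \colon T \to T$ be the $n$th power map.
Pulling back along $[n]$ changes the actions and leaves the spaces alone, and $X$ is still a finite $T$-CW-complex.

\begin{lemma}\label{lem:isogeny}
The pair $([n]^*P, [n]^*\Lambda)$ is admissible.
If $[n]^*P$ has a twisted bundle of rank $r$, then so does $P$.
\end{lemma}

\begin{proof}
Let $H = T_x$.
The new isotropy group is $L = [n]^{-1}(H)$.
The $n$th powers of elements of $L$ fill out $H$, so $L' = H'$.
We must therefore lift $[n] \colon H' \to H$ to a homomorphism $H' \to \tilde T_x$.
The preimage of $H'$ in $\tilde T_x$ is abelian, because its commutator is a bimultiplicative map $H' \times H' \to \mu_n$.
Hence $h \mapsto \tilde h^n$, where $\tilde h$ is any preimage of $h$, is a well-defined continuous homomorphism.
This is the required lift.

Now let $E$ be a twisted bundle for $[n]^*P$.
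The kernel of $[n]$ acts trivially on $P$, so $E$ is a sum of isotypic subbundles $E_\kappa$ indexed by the characters $\kappa$ of this kernel.
Extend each $\kappa$ to a character $\tilde\kappa$ of $T$.
The kernel acts trivially on $\bigoplus_\kappa E_\kappa \otimes \tilde\kappa^{-1}$, which is therefore a twisted bundle for $P$.
\end{proof}

From now on, assume that $(P,\Lambda)$ is admissible.
Only finitely many subgroups $H \subseteq T$ occur as isotropy groups.
For each of them, extend every character of $H/H'$ from $H$ to $T$, and let $W_H$ be the sum of these extensions.
Define
\[
    W = \C^n \otimes \bigotimes_H W_H,
\]
and let $w$ be its character.
The dimension of $W$ divides a power of $n$.
The restriction of $W_H$ to $H$ is the regular representation of $H/H'$, so
\begin{equation}\label{eq:vanish}
    w(h) = 0 \quad \text{for all } h \in H \setminus H' \text{ and all isotropy groups } H.
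\end{equation}

\begin{lemma}\label{lem:fibres}
For each $x \in X$ there is a representation $e_x$ of $\hat T_x$ of weight $1$ whose character on $\tilde T_x$ is given by
\begin{equation}\label{eq:character}
    \zeta \sigma_x(h) \longmapsto \zeta\, w(h), \qquad \zeta \in \mu_n,\ h \in T_x',
\end{equation}
and vanishes on all other elements.
It satisfies $e_x^{\otimes n} \cong \Lambda_x \otimes W^{\otimes n}$.
If $H \subseteq T_x$ is also an isotropy group, then the character of $e_x$ on the preimage of $H$ is given by the same rule, with $H'$ in place of $T'_x$.
\end{lemma}

\begin{proof}
The subgroup $\mu_n \times \sigma_x(T'_x)$ is normal in $\tilde T_x$, of index $m = |T_x/T'_x|$.
Conjugation fixes it pointwise, by the uniqueness of $\sigma_x$.
The restriction of $W_{T_x}$ to $T'_x$ is trivial of dimension $m$, so $W|_{T'_x} \cong \C^m \otimes U$ for some representation $U$.
Let $\mu_n$ act on $U$ by scalar multiplication, and let $e_x$ be the representation of $\tilde T_x$ induced from $U$.
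It has the stated character.

By \eqref{eq:vanish}, the $n$th power of this character is $w^n$ on all of $\tilde T_x$.
Since $\Lambda_x$ is trivial on $\tilde T_x$, and both $e_x^{\otimes n}$ and $\Lambda_x \otimes W^{\otimes n}$ have weight $n$, they are isomorphic.

For the last statement, $\sigma_x$ restricts to the unique splitting over $H' \subseteq T'_x$.
Over an element $h \in H \setminus H'$, the character of $e_x$ is either zero or a multiple of $w(h)$, and so it vanishes by \eqref{eq:vanish}.
\end{proof}

We can now treat torus actions.

\begin{theorem}\label{thm:torus}
Let $T$ be a torus and $P$ a twist on a finite $T$-CW-complex $X$ that has a line bundle $\Lambda$ of weight $n \geq 1$.
Then $P$ has a twisted bundle whose rank is constant and divides a power of $n$.
\end{theorem}

\begin{proof}
If $n=1$, take $\Lambda$.
Otherwise, by Lemma \ref{lem:isogeny}, we may assume that $(P,\Lambda)$ is admissible.
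For $k \geq 1$, define a \emph{root of level $k$} over a subcomplex $Y$ to be a twisted bundle $E$ on $Y$ together with a unitary isomorphism
\[
    \varphi \colon E^{\otimes n} \xrightarrow{\,\,\cong\,\,} \Lambda|_Y \otimes W^{\otimes kn},
\]
such that $E_y \cong e_y \otimes W^{\otimes (k-1)}$ for every $y \in Y$.
Tensoring with $W$ turns a root of level $k$ into one of level $k+1$.
By Lemma \ref{lem:fibres}, there is a root of level $1$ over the $0$-skeleton.

Suppose that we have a root $(E,\varphi)$ of level $k$ over $Y$, and attach a cell $T/H \times D^d$ with $d \geq 1$ and centre $x$.
The pull-backs of $P$ and $\Lambda$ to this cell are pulled back from the orbit of $x$.
On the boundary, $E$ thus becomes a $\hat T_x$-vector bundle over $S^{d-1}$, and $\varphi$ identifies its $n$th tensor power with the product bundle with fibre $\Lambda_x \otimes W^{\otimes kn}$.
Each fibre of $E$ over $S^{d-1}$ is the restriction of some $e_y \otimes W^{\otimes(k-1)}$, where $T_y \supseteq H$.
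By the last part of Lemma \ref{lem:fibres}, all these restrictions are isomorphic to $e = e_x \otimes W^{\otimes(k-1)}$.

The representation $e$ satisfies \eqref{eq:root}, so Proposition \ref{prop:extend} applies.
For some $j$, the pair $(E \otimes W^{\otimes j}, \varphi \otimes 1)$ extends over the cell.
The new fibres have the characters prescribed by \eqref{eq:character}, so the extension is a root of level $k+j$.

After finitely many steps we have a root over $X$.
Its rank is a power of $\dim W$, which divides a power of $n$.
\end{proof}

\section{The General Case: Compact Lie Groups}\label{sec:general}

It remains to pass from a maximal torus to the whole group.
The average of a projection over $G$ is usually far from being a projection.
The next lemma says that this can be repaired by first tensoring with the projection onto a highest weight vector in a large representation.

\begin{lemma}\label{lem:toeplitz}
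Let $G$ be a compact connected Lie group with maximal torus $T$, and let $A$ be a $G$-C*-algebra containing a non-zero $T$-invariant projection $p$.
Then $A \otimes \End(V)$ contains a non-zero $G$-invariant projection for some finite-dimensional representation $V$.
\end{lemma}

\begin{proof}
Fix a regular dominant weight $\lambda$.
Let $V_k$ be the irreducible representation with highest weight $k\lambda$, let $d_k$ be its dimension, and let $v_k \in V_k$ be a highest weight vector of norm one.
Put $h(g) = |\langle g v_1, v_1 \rangle|$.
As $\lambda$ is regular, $h(g)=1$ only for $g \in T$.
We may take $v_k = v_1^{\otimes k}$, so $|\langle g v_k, v_k \rangle| = h(g)^k$, and Schur orthogonality gives $\int_G h^{2k} = 1/d_k$.

We claim that
\[
    \varepsilon_k = d_k \int_G h(g)^k \, \| g \cdot p - p \| \, dg
\]
tends to zero along even $k$.
Given $\delta > 0$, the set where $\|g \cdot p - p\| \geq \delta$ is compact and disjoint from $T$, so $h \leq c < 1$ on it.
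Thus
\[
    \varepsilon_k \leq \delta \, \frac{d_k}{d_{k/2}} + 2 d_k c^k.
\]
By the Weyl dimension formula, $d_k$ grows polynomially and $d_k/d_{k/2}$ is bounded.
This proves the claim.

Choose $k$ with $\varepsilon_k < 1/4$, let $p_k$ be the projection onto $\C v_k$, and define
\[
    q = d_k \int_G g \cdot (p \otimes p_k) \, dg \in A \otimes \End(V_k).
\]
This element is $G$-invariant.
Represent $A$ faithfully on a Hilbert space $\Hi_A$, and consider the isometry
\[
    J \colon \Hi_A \otimes V_k \to L^2(G;\Hi_A), \quad J(\xi \otimes v)(g) = \sqrt{d_k}\, \langle v, g v_k \rangle\, \xi.
\]
Let $M$ be the projection on $L^2(G;\Hi_A)$ given by multiplication with $g \mapsto g \cdot p$, and let $\Pi = JJ^*$.
Then $q = J^*MJ$.
The commutator $[M,\Pi]$ is the integral operator with kernel
\[
    d_k \langle g' v_k, g v_k \rangle \, (g \cdot p - g' \cdot p).
\]
The norm of this kernel at $(g,g')$ is $d_k\, h(g^{-1}g')^k \, \| g^{-1}g' \cdot p - p \|$, so Young's inequality gives $\|[M,\Pi]\| \leq \varepsilon_k$.
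Since $(1-\Pi)MJ = (1-\Pi)[M,\Pi]J$, we obtain
\[
    \| q - q^2 \| = \| J^* M (1-\Pi) M J \| \leq \varepsilon_k^2 < \tfrac{1}{16}.
\]
Hence $1/2$ is not in the spectrum of $q$, and the spectral projection of $q$ for $(1/2,\infty)$ is a $G$-invariant projection in $A \otimes \End(V_k)$.

To see that it is non-zero, compress $q$ to $A \otimes p_k$.
The result is $d_k \int_G h(g)^{2k}\, g \cdot p \, dg$, which is within $\varepsilon_k$ of $p$.
Therefore $\|q\| > 3/4$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be a compact Lie group and $P$ a stable twist on a finite $G$-CW-complex $X$.
Then $P$ has a twisted bundle of constant positive rank if and only if $[P] \in H^3_G(X;\Z)$ is torsion.
\end{theorem}

\begin{proof}
Necessity was noted in Section \ref{sec:setup}.
Suppose that $[P]$ has order $n$, so that there is a line bundle of weight $n$.
We may assume that $X/G$ is connected, because direct sums can be used to make the ranks on different components agree.

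Embed $G$ in a unitary group $U(N)$.
Induction replaces $X$ with the connected finite $U(N)$-CW-complex $U(N) \times_G X$, and it does not change the twisted bundles.
We may therefore assume that $G = U(N)$ and that $X$ is connected.

Let $T \subseteq G$ be a maximal torus.
As a $T$-space, $X$ is homotopy equivalent to a finite $T$-CW-complex \cite{Illman90}.
By Theorem \ref{thm:torus} and homotopy invariance, there is a non-zero $T$-equivariant twisted bundle $E$ on $X$, whose rank divides a power of $n$.
By Lemma \ref{lem:projections}, it gives a non-zero $T$-invariant projection in some $M_m(A_P)$.
Lemma \ref{lem:toeplitz} produces a non-zero $G$-invariant projection in $A_P \otimes \End(\C^m \otimes V)$.
Its range is a $G$-equivariant twisted bundle, and its rank is constant and positive because $X$ is connected.
\end{proof}

Let $\Br_G(X)$ be the group of $G$-equivariant bundles of matrix algebras on $X$ under tensor product, modulo those of the form $\End(V)$ for a $G$-vector bundle $V$.

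\begin{corollary}\label{cor:brauer}
Let $G$ be a compact Lie group and $X$ a finite $G$-CW-complex.
The Dixmier--Douady class is an isomorphism $\Br_G(X) \cong \Tors H^3_G(X;\Z)$.
If $P$ is a stable torsion twist, then $K^0_G(X,P)$ is the Grothendieck group of twisted bundles.
\end{corollary}

\begin{proof}
A bundle of matrix algebras has the form $\End(E)$ for a twisted bundle $E$ of the associated stable twist, so its class is torsion.
If the class vanishes, then there is a twisted line bundle $\Lambda$, and $\End(E) = \End(E \otimes \Lambda^{-1})$ is trivial in $\Br_G(X)$.
Surjectivity is Theorem \ref{thm:main}.

For the second statement, let $E$ be a twisted bundle of positive rank.
The sections of $\Hom(E,\Hi_P)$ form an equivariant Morita equivalence between $A_P$ and the unital algebra $B$ of sections of $\End(E)$.
The group $K_0^G(B)$ is the Grothendieck group of finitely generated projective equivariant $B$-modules.
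By the Serre--Swan theorem, these are the modules of sections of $\Hom(E,F)$ for twisted bundles $F$.
\end{proof}

Suppose that $X/G$ is connected.
The \emph{period} of a torsion twist is the order of its class, and its \emph{index} is the greatest common divisor of the ranks of its twisted bundles.

\begin{corollary}\label{cor:index}
The period of a stable torsion twist divides its index, and the index divides a power of the period.
\end{corollary}

\begin{proof}
The first statement follows by taking determinants.
For the second, assume as in the proof of Theorem \ref{thm:main} that $G = U(N)$, and let $E$ be the $T$-equivariant twisted bundle constructed there.
For every $U(N)$-C*-algebra $A$, the natural map
\[
    R(T) \otimes_{R(G)} K_*^G(A) \to K_*^T(A)
\]
is an isomorphism \cite[\S 3]{RosenbergSchochet}.
By Corollary \ref{cor:brauer}, the class of $E$ is therefore an $R(T)$-linear combination of $G$-equivariant twisted bundles.
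Taking ranks, we see that the index divides the rank of $E$, which divides a power of the period.
\end{proof}

\section{Proper Lie Groupoids}\label{sec:groupoids}

Let $\Gamma \rightrightarrows M$ be a proper Lie groupoid with compact orbit space.
A \emph{representation} is a smooth complex vector bundle of finite rank on $M$ with a linear action of $\Gamma$.
By properness we may take it to be unitary.
It is \emph{faithful} if every isotropy group $\Gamma_x$ acts faithfully, and \emph{almost faithful} if every $\Gamma_x$ acts with finite kernel.

Following \cite{TXL}, a twist on $\Gamma$ is a $U(1)$-central extension of a Morita equivalent Lie groupoid, and a twisted bundle is a representation of the extension of weight $1$.
The twist is torsion exactly when it has a line bundle of some weight $n \geq 1$.

We use the slice theorem for proper Lie groupoids \cite{Zung,CrainicStruchiner}.
It says that, near the orbit of $x$, the groupoid is Morita equivalent to the linear action of $\Gamma_x$ on a ball in the normal space $T_xM/T_x(\Gamma x)$.

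\begin{theorem}\label{thm:groupoid}
For a proper Lie groupoid $\Gamma$ with compact orbit space, the following are equivalent:
\begin{enumerate}
\item $\Gamma$ has an almost faithful representation.
\item $\Gamma$ has a faithful representation.
\item $\Gamma$ is Morita equivalent to the action of a compact Lie group on a compact manifold.
\end{enumerate}
If they hold, then every torsion twist on $\Gamma$ has a twisted bundle of positive rank.
\end{theorem}

\begin{proof}
The equivalence of (2) and (3) is well known.
If $E$ is faithful of rank $r$, then $\Gamma$ acts freely and properly on its unitary frame bundle $Q$, and $\Gamma$ is Morita equivalent to the action of $U(r)$ on the compact manifold $Q/\Gamma$.
Conversely, every compact Lie group has a faithful representation.
A compact smooth $G$-manifold is a finite $G$-CW-complex \cite{Illman83}, so (3) implies the last statement by Theorem \ref{thm:main} and Lemma \ref{lem:smooth}.
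Clearly (2) implies (1).

Now let $E$ be almost faithful, of constant rank $r$ without loss of generality, and let $N_x \subseteq \Gamma_x$ be the kernel of the action on $E_x$.
We first arrange that the groups $N_x$ form a locally trivial bundle.
The isotropy groups of the action of $\Gamma$ on the frame bundle $Q$ are the finite groups $N_x$.
Its orbits therefore form a foliation of $Q$, and $\Gamma \ltimes Q$ acts on the normal bundle $\nu$ of this foliation.
This action commutes with the free action of $U(r)$, so $\nu$ descends to a real representation $\bar\nu$ of $\Gamma$.
The differential of $Q \to M$ induces $\Gamma_x$-equivariant surjections $\bar\nu_x \to T_xM/T_x(\Gamma x)$.
After replacing $E$ with $E \oplus (\bar\nu \otimes \C)$, we may thus assume that $N_x$ acts trivially on the normal space at $x$.

On a small slice at $x$, the bundle $E$ is equivariantly a product with fibre $E_x$, and $N_x$ fixes every point.
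The kernel at each point of the slice is therefore $N_x$.
It follows that $\N = \bigcup_x N_x$ is a closed normal subgroupoid of $\Gamma$ and a locally trivial bundle of finite groups over $M$.
The quotient $\bar\Gamma = \Gamma/\N$ is a proper Lie groupoid on which $E$ is faithful.

Let $\hat M \to M$ be the finite covering whose fibre at $x$ is the set of isomorphism classes of irreducible representations of $N_x$.
The groupoid $\Gamma$ acts on $\hat M$ by conjugation, and this action factors through $\bar\Gamma$.
The groupoid $\bar\Gamma \ltimes \hat M$ is proper, has compact orbit space, and satisfies (2).
By what we have already shown, all its torsion twists have twisted bundles of positive rank.

We apply this to the Mackey obstruction.
Cover $\hat M$ by open sets $U_i$ on which $\N$ is trivialised and the irreducible representation is a fixed unitary representation $\rho_i$ on a space $V_i$.
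Let $S$ be the Lie groupoid with object space $\coprod_i U_i$ defined as follows.
An arrow from $a \in U_i$ to $b \in U_j$ is a pair $(\gamma,u)$, where $\gamma \colon a \to b$ is an arrow of $\Gamma \ltimes \hat M$ and $u \colon V_i \to V_j$ is a unitary map with
\[
    u \rho_i(g) = \rho_j(\gamma g \gamma^{-1}) u \quad \text{for all } g \in N_a.
\]
Here $N_a$ is the fibre of $\N$ at the image of $a$ in $M$.
By Schur's lemma, $S$ is a twist on $\Gamma \ltimes \hat M$.
The spaces $V_i$ form a representation $V$ of $S$ of weight $1$.

The arrows $(g,\rho_i(g))$ with $g \in N_a$ form a normal subgroupoid of $S$ that meets $U(1)$ trivially.
The quotient $\bar S$ is a twist on $\bar\Gamma \ltimes \hat M$.
Let $n$ be a common multiple of the finitely many numbers $|N_a| \cdot \dim V_i$.
The line bundle $(\det V)^{\otimes n/\dim V}$ has weight $n$, and the normal subgroupoid acts trivially on it.
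Hence $\bar S$ is torsion, and it has a twisted bundle $F$ of positive rank.

The representation $V \otimes F^*$ of $S$ has weight $0$, so it is a representation of $\Gamma \ltimes \hat M$.
On its fibre at the point $(x,[\rho])$, the group $N_x$ acts by a non-zero multiple of $\rho$.
Its direct image under $\hat M \to M$ is therefore a representation of $\Gamma$ that is faithful on every $N_x$.
The sum of this representation and $E$ is faithful.
\end{proof}

\section{Examples}\label{sec:examples}

We begin by showing that the last statement of Theorem \ref{thm:groupoid} needs its hypothesis.
The remaining examples are applications of our positive results.

\begin{theorem}\label{thm:counter}
For every $n \geq 2$ there is a proper Lie groupoid with orbit space $S^1$ and a twist of order $n$ on it that has no non-zero twisted bundle.
\end{theorem}

\begin{proof}
Let $T = U(1)^2$, identify its characters with $\Z^2$, and put
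\[
    A = \begin{pmatrix} n+1 & 1 \\ n & 1 \end{pmatrix} \in SL_2(\Z), \qquad b = \begin{pmatrix} 0 \\ 1 \end{pmatrix}.
\]
Let $\phi$ be the automorphism of $T$ with $\lambda \circ \phi = A\lambda$ for all characters $\lambda$.
The group $L = T \rtimes_\phi \Z$ acts properly on $\R$ through the translation action of $\Z$, with quotient $S^1$.
Define a central extension of $L$ by
\[
    \hat L = \bigl( T \times U(1) \bigr) \rtimes \Z, \qquad (t,z) \mapsto \bigl( \phi(t), b(t) z \bigr).
\]
Then $\hat L \ltimes \R$ is a twist on $L \ltimes \R$.

Consider a non-zero bundle of weight $k$.
The characters of $T$ that occur in a fibre form a finite non-empty subset of $\Z^2$.
This set does not depend on the fibre, because $\R$ is connected.
Comparing the fibres at $0$ and $1$ shows that it is invariant under
\[
    \lambda \longmapsto A\lambda + kb.
\]
The matrix $A$ has determinant $1$ and trace $n+2$, so none of its eigenvalues is a root of unity.
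The only periodic point of this affine map on $\R^2$ is therefore its fixed point, and we conclude that $kb \in (1-A)\Z^2$.
Conversely, if this holds, then the fixed point defines a character of $\hat L$, and hence a line bundle, of weight $k$.

The lattice $(1-A)\Z^2$ consists of the vectors whose second entry is divisible by $n$.
Thus there is a line bundle of weight $n$, and there is no non-zero bundle of weight $k$ for $0 < k < n$.
\end{proof}

\begin{example}
The obstruction in Theorem \ref{thm:counter} cannot be seen on finite subgroups of $T$.
If we replace $T$ by its subgroup of $m$-torsion points, then the set of characters becomes $(\Z/m)^2$.
Every orbit of the affine map is now finite and defines a twisted bundle.
\end{example}

\begin{example}
Let $L$ be a Lie group, with possibly infinitely many components, such that the centre of its identity component $L^0$ contains no circle.
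Suppose that $L$ acts properly and cocompactly on a manifold $M$.
For a compact subgroup $H \subseteq L$, the kernel of the adjoint action of $H$ on the Lie algebra of $L$ is finite, since its identity component is a torus in the centre of $L^0$.
The complexified adjoint representation is therefore almost faithful on $L \ltimes M$.
By Theorem \ref{thm:groupoid}, there is an $L$-vector bundle on $M$ on which all isotropy groups act faithfully, and every torsion twist has a twisted bundle.
For discrete $L$, the existence of the faithful bundle is due to L\"uck and Oliver \cite{LuckOliver}.
Theorem \ref{thm:counter} shows that the condition on the centre cannot be dropped.
\end{example}

\begin{example}
Let $\Gamma$ be a proper Lie groupoid with finite isotropy groups and compact orbit space, and let a compact Lie group $G$ act on it by automorphisms.
The projection $\Gamma \rtimes G \to G$ has finite kernels on isotropy groups, so a faithful representation of $G$ pulls back to an almost faithful one.
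The compact orbifold presented by $\Gamma$ therefore has a faithful $G$-equivariant vector bundle.
This is an equivariant form of Pardon's theorem for compact orbifolds.
\end{example}

\begin{example}
Let $(E,P)$ and $(\hat E,\hat P)$ be $G$-equivariantly T-dual pairs of circle bundles over a compact $G$-manifold $X$, in the sense of \cite{DoveSchick}.
Assume that $c_1(E)$ and $[P]$ are torsion.
By the Gysin sequence, the pull-back from $\hat E$ to $E \times_X \hat E$ is injective on rational equivariant cohomology.
The two twists agree on $E \times_X \hat E$, so $[\hat P]$ is torsion too.
By Corollary \ref{cor:brauer}, the T-duality isomorphism of Dove and Schick is in this case an isomorphism, with a degree shift, between the equivariant K-theories of two bundles of matrix algebras.
\end{example}

\appendix
\section{Smooth Representations}

The bundles of Theorem \ref{thm:main} are only continuous.
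In Section \ref{sec:groupoids} we used the following standard lemma, applied to the central extension that defines the twist.

\begin{lemma}\label{lem:smooth}
Every continuous representation $F$ of a proper Lie groupoid with compact orbit space is isomorphic to a smooth one.
\end{lemma}

\begin{proof}
By the slice theorem, this is true on an invariant neighbourhood of each orbit.
By compactness, it suffices to show that if it is true on invariant open sets $U$ and $V$, then it is true on their union.

Let $F_U$ and $F_V$ be smooth unitary representations isomorphic to $F|_U$ and $F|_V$, and let $\psi \colon F_U \to F_V$ be the resulting continuous isomorphism over $U \cap V$.
Approximate $\psi$ by a smooth bundle map and average it, using a Haar system and a cut-off function.
This gives a smooth equivariant map $\psi'$ with $\|\psi' - \psi\| < \|\psi^{-1}\|^{-1}$ at every point.
Gluing $F_U$ and $F_V$ with $\psi'$ yields a smooth representation $F'$ on $U \cup V$.

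Combine the two local isomorphisms from $F'$ to $F$ using an invariant partition of unity $f_U + f_V = 1$.
Over $U \cap V$, the resulting map is the endomorphism $f_U + f_V \psi^{-1}\psi'$ of $F_U$, which is invertible.
Hence $F' \cong F|_{U \cup V}$.
\end{proof}

\end{document}
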